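# The sharp local embedding and composition operators for Hardy spaces of Dirichlet series with p < 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<p<2$ we show that the best constant in the local embedding inequality for Dirichlet polynomials of length $N$ is $\exp\big(\Theta((2-p)^{2/3}(\log\log N)^{1/3})\big)$. We apply the method to composition operators of characteristic zero. Boundedness on one space $\mathcal H^p$ with $p<2$ forces compactness on $\mathcal H^2$. Membership in any Schatten class on $\mathcal H^2$ forces compactness on every $\mathcal H^p$. Both statements have quantitative forms that are optimal up to a constant in the exponent. For Dirichlet polynomial symbols we characterize boundedness completely.

## 1. Introduction

For $0<p<\infty$, the space $\mathcal H^p$ is the completion of the Dirichlet polynomials $f(s)=\sum_{\nu\le N}b_\nu\nu^{-s}$ under
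$$\|f\|_p^p=\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|f(it)|^p\,dt .$$
We call $N$ the length of $f$, and we write points of the plane as $w=\frac12+\delta+it$.

Let $\mathfrak G_0$ be the class of Dirichlet series $\varphi$ that converge uniformly in each half-plane $\Re s>\varepsilon>0$ and map $\Re s>0$ into $\Re w>\frac12$. Put $C_\varphi f=f\circ\varphi$. Gordon and Hedenmalm [GH] proved that $C_\varphi$ is bounded on $\mathcal H^2$. Boundedness on $\mathcal H^p$ is tied to the *local embedding problem*, which concerns
$$\Lambda_p(N)=\sup_{f\text{ of length}\le N}\frac{\int_0^1|f(\frac12+it)|^pdt}{\|f\|_p^p},\qquad 
\Lambda_p^*(\delta)=\sup_{f\in\mathcal H^p}\frac{\int_0^1|f(\frac12+\delta+it)|^pdt}{\|f\|_p^p}.$$

### Previous results

The constants $\Lambda_p(N)$ are bounded for $p=2$ [HLS]. Chen, Fang, Guo, Hou, Shao and Zhou [C+] recently proved that they are bounded for every $p>2$. Hence every $\varphi\in\mathfrak G_0$ gives a bounded operator when $p\ge2$.

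For $p<2$ the embedding fails, since Harper's theorem [Ha] gives $\Lambda_p(N)\gtrsim_p(\log\log N)^{p/4}$. The best upper bound I know of is $\Lambda_p(N)\lesssim_p(\log N)^{1-p/2}$ for $1\le p<2$. It follows from the Bergman space embedding of Bayart and Brevig [BB, Theorem 1].

For composition operators with $p<2$, only special cases were known.

* The symbol $\frac12+\frac{1-2^{-s}}{1+2^{-s}}$ gives an unbounded operator, by [Ha] and [BB, Theorem 3].
* Linear symbols in at least two primes give bounded operators for $p\ge1$ [BB, Theorem 2]. The symbol $\frac32-2^{-s}$ was left open there.
* Bayart and Kouroupis [BK, Theorem 1.4] proved boundedness when the range lies in the sector $|\arg(w-\frac12)|<p\pi/4$. They call the general problem open and challenging.

### New results

Put $\beta_p=(2-p)^{2/3}$. The letters $c,C$ denote positive absolute constants, which may change from line to line.

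**Theorem 1.** *For $0<p<2$ and $N\ge N_0(p)$,*
$$\exp\big(c\beta_p(\log\log N)^{1/3}\big)\le\Lambda_p(N)\le\exp\big(C\beta_p(\log\log N)^{1/3}\big).$$
*The same bounds hold for $\Lambda_p^*(\delta)$, $0<\delta\le\delta_0(p)$, with $\log(1/\delta)$ in place of $\log\log N$.*

For $\varphi\in\mathfrak G_0$, let $s_K$ be the $K$-th approximation number of $C_\varphi$ on $\mathcal H^2$. Let $\mu_\varphi$ be the distribution of the boundary values of $\varphi$ (see Section 6), and put
$$S(\tau,h)=\{0\le\delta\le h,\ |t-\tau|\le h\},\qquad \varrho(h)=\sup_{\tau\in\mathbb R}\frac{\mu_\varphi(S(\tau,h))}h .$$

**Theorem 2.** *There is an absolute constant $A$ such that the following hold for symbols in $\mathfrak G_0$.*

*(a) If $C_\varphi$ is bounded on $\mathcal H^p$ for some $p<2$, then it is compact on $\mathcal H^2$. Moreover $\varrho(h)=O\big(e^{-c\beta_p(\log\log(1/h))^{1/3}}\big)$ as $h\to0$.*

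*(b) If $s_K=O\big(e^{-A(\log K)^{1/3}}\big)$, or if $\varrho(h)=O\big(e^{-A(\log(1/h))^{1/3}}\big)$, then $C_\varphi$ is compact on $\mathcal H^p$ for every $0<p<\infty$. In particular this holds if $C_\varphi$ lies in some Schatten class on $\mathcal H^2$.*

*(c) For every $b>0$ there is a symbol that satisfies both conditions in (b) with $b$ in place of $A$ and has the following property. For $0<p<2$, the operator $C_\varphi$ is unbounded on $\mathcal H^p$ if $b<c\beta_p$, and bounded if $b>C\beta_p$.*

*(d) There is a symbol for which $C_\varphi$ is compact on every $\mathcal H^p$ and $\varrho(h)\gtrsim e^{-2A(\log\log(1/h))^{1/3}}$ as $h\to0$.*

By (c) and (d), the rates in (b) and (a) are optimal up to the constant in the exponent. By (c), boundedness really depends on $p\in(0,2)$. Combining (b) with the Schatten class result [BK, Theorem 1.3] shows that every sector $|\arg(w-\frac12)|<\alpha$ with $\alpha<\pi/2$ works for every $p$.

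**Theorem 3.** *Let $\varphi\in\mathfrak G_0$ be a Dirichlet polynomial, with Bohr lift $\Phi$ on $\mathbb T^d$. The following are equivalent.*

1. *$C_\varphi$ is bounded on $\mathcal H^p$ for some $0<p<2$.*
2. *$C_\varphi$ is compact on $\mathcal H^2$.*
3. *No level set $\{z\in\mathbb T^d:\Phi(z)=\frac12+i\tau\}$, $\tau\in\mathbb R$, contains a nonempty smooth submanifold of dimension $d-1$.*
4. *$C_\varphi$ is compact on $\mathcal H^p$ for every $0<p<\infty$.*

*In particular, $\frac32-2^{-s}$ gives an unbounded operator on $\mathcal H^p$ for every $p<2$.*

I do not determine the exact constant in the exponent of Theorem 1, and I do not obtain an exact boundedness criterion for arbitrary symbols.

### Method

The lower bound uses Euler products whose exponent decreases from $2/p$ to $1$ as the primes grow. This is modelled on the $T^{1/3}$ slowdown of branching Brownian motion with decreasing variance, found by Fang and Zeitouni [FZ] and refined in [MZ]. Tilting by an Euler product is a device from [Ha].

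The upper bound conditions Poisson measure on a rotation-invariant small-ball event. The conditioned measure still satisfies Jensen's inequality. The proofs do not use the theorems of [Ha] or [C+].

## 2. Preliminaries

The letter $q$ always denotes a prime. Implied constants are absolute in Sections 2–5.

Let $\mathbb T_x$ be the torus with coordinates $(z_q)_{q\le x}$, and let $\mathbb E$ and $\mathbb P$ refer to Haar measure. Put $a(w)=(q^{-w})_{q\le x}$. A Dirichlet polynomial in the primes $q\le x$ has the form $f(w)=F(a(w))$ for a polynomial $F$, its Bohr lift, and $\|f\|_p^p=\mathbb E|F|^p$. The norms are invariant under vertical translation.

We use three known inequalities:

* the bound $|f(w)|^p\le\zeta(1+2\delta)\|f\|_p^p$ for $\delta>0$ (see [B]);
* the local embedding $\sup_N\Lambda_2(N)<\infty$ [HLS];
* Helson's inequality $\sum|b_\nu|^2/d(\nu)\le\|f\|_1^2$, where $d(\nu)$ is the number of divisors [He].

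The prime number theorem gives $\sum_{q\le e^u}1/q=\log u+\text{const}+O(u^{-2})$. Let $V\ge U\ge\frac1{10}$, $\Re\xi\ge0$ and $|\xi|\le10$. Partial summation and integration by parts give
$$\sum_{e^U<q\le e^V}q^{-1-\xi}=\int_U^Ve^{-\xi u}\frac{du}u+O\Big(\frac1U\Big),\qquad\Big|\int_U^Ve^{-\xi u}\frac{du}u\Big|\le\frac2{|\xi|U}.\tag{2.1}$$

For $|a|<1$ let $P_a(z)=(1-|a|^2)/|1-\bar az|^2$ and $\psi_a(\omega)=(a+\omega)/(1+\bar a\omega)$. If $\omega$ is uniform on $\mathbb T$, then $\psi_a(\omega)$ has density $P_a$, and
$$P_a(\psi_a(\omega))=\frac{|1+\bar a\omega|^2}{1-|a|^2}.\tag{2.2}$$
For vectors $a$ and $\omega$, the map $\psi_a$ acts coordinatewise.

## 3. The lower bound

**Proposition 4.** *Let $0<p<2$, $n\ge n_0(p)$, $0<\ell\le1$ and $\tau\in\mathbb R$. Let $\mu$ be a finite measure on the rectangle*
$$\Pi=\{0\le\delta\le e^{-n}\ell,\ |t-\tau|\le\ell\}.$$
*Then there is a Dirichlet polynomial $f\ne0$ with*
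$$\int_\Pi|f|^pd\mu\ge e^{c\beta_pn^{1/3}}\,\frac{\mu(\Pi)}\ell\,\|f\|_p^p .$$
*If $\ell=1$, then $f$ can be taken of length at most $\exp(e^{3n})$.*

*Proof.* We may take $\tau=0$. It suffices to treat $p\ge\frac12$ with length $\exp(e^{2n})$. Indeed, for smaller $p$ we choose an integer $k$ with $kp\in[\frac12,1]$ and take the $k$-th power of the polynomial found for $kp$. Put
$$r=\frac p2,\qquad\theta=\frac1r-1\in(0,3],\qquad m=\lfloor(\theta^2n)^{1/3}\rfloor,\qquad x_j=\exp(e^{jn/m}/\ell)\quad(0\le j\le m).$$
For $n\ge n_0(p)$ both $m$ and $n/m$ are large. Define
$$Y_0(z)=\prod_{q\le x_0}\frac{1-1/q}{1-z_qq^{-1/2}},\qquad Y_j(z,u)=\prod_{x_{j-1}<q\le x_j}\frac{1-1/q}{1-z_qq^{-1/2+iu}}\quad(1\le j\le m).$$
Let $Z_0=1$ and $Z_j=Y_1\cdots Y_j$. Let $\mathcal U=[-\ell,\ell]\cap e^{-n}\ell\,\mathbb Z$, so that $|\mathcal U|\le3e^n$. With independent $\epsilon_u$ uniform on $\mathbb T$, set
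$$H_u(z)=Z_m(z,u)\prod_{j=0}^{m-1}Z_j(z,u)^{\theta/m},\qquad F=Y_0^{2/p}\sum_{u\in\mathcal U}\epsilon_uH_u .$$
Powers are defined by the principal logarithm of each Euler factor. Thus $F$ is holomorphic near the closed polydisc.

*Step 1: values on $\Pi$.* For $\Re\xi\ge0$,
$$\sum_{q\le y}\Big|\log\frac{1-1/q}{1-q^{-1-\xi}}\Big|\le2|\xi|\sum_{q\le y}\frac{\log q}q\lesssim|\xi|\log y .$$
Given $w\in\Pi$, choose $u\in\mathcal U$ with $|t-u|\le e^{-n}\ell=1/\log x_m$. The estimate gives $|H_u(a(w))|\asymp1$ and $|Y_0(a(w))|\asymp1$. Subharmonicity in the variable $\bar\epsilon_u$ then gives
$$\mathbb E_\epsilon|F(a(w))|^p\gtrsim1\qquad(w\in\Pi).\tag{3.1}$$

*Step 2: a maximal function.* Let $M=\max_{0\le j\le m}\sup_{|u|\le\ell}|Z_j(z,u)|^2$. We claim that $\mathbb EM\lesssim m$. By Parseval's identity,
$$\mathbb E|Z_j|^2=\kappa_j:=\prod_{x_0<q\le x_j}\Big(1-\frac1q\Big)\asymp e^{-jn/m},\qquad\mathbb E|\partial_uZ_j|^2=\kappa_j\sum_\nu\frac{\kappa_j}\nu\log^2\nu .$$
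Here $\nu$ runs over the integers composed of primes in $(x_0,x_j]$. Under the probability weights $\kappa_j/\nu$, the exponents of these primes are independent geometric variables. So $\log\nu$ has mean $O(\log x_j)$ and variance $O(\log^2x_j)$.

The inequality $\sup|g|^2\le\frac1{2\ell}\int|g|^2+2\int|gg'|$ on $[-\ell,\ell]$ now gives
$$\mathbb E\sup_u|Z_j|^2\lesssim\kappa_j(1+\ell\log x_j)\lesssim1 .$$
Summing over $j$ proves the claim.

*Step 3: a gain from every block.* Both $|Z_{j-1}|^2$ and $|Z_{j-1}Y_j|^2$ are at most $M$. Hence
$$|H_u|^2\le M^\theta\prod_{j=1}^m|Y_j|^2\min\big(1,|Y_j|^{-2\theta/m}\big).$$
The $m$ factors in the product are independent. With $a_q=q^{-1/2-iu}$ we have $|Y_j|^2=\prod(1-1/q)P_{a_q}(z_q)$. By (2.2), the $j$-th factor has expectation
$$\frac{\kappa_j}{\kappa_{j-1}}\,\mathbb E\min\big(1,e^{-\theta X_j/m}\big),\qquad X_j=\sum_{x_{j-1}<q\le x_j}\log|1+\bar a_q\omega_q|^2 .$$

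The summands of $X_j$ are independent and centred. They have variance at least $2/q$ and size $O(q^{-1/2})$. Thus $\operatorname{Var}X_j\ge n/m$, and the Berry–Esseen theorem gives $\mathbb P(X_j\ge\sqrt{n/m})\ge\frac1{10}$. Since $\frac\theta m\sqrt{n/m}\ge1$,
$$\mathbb E\min(1,e^{-\theta X_j/m})\le1-\tfrac1{10}(1-e^{-1})\le e^{-1/20}.$$
Writing $\Sigma=\sum_{u\in\mathcal U}|H_u|^2$, we obtain
$$\mathbb E[M^{-\theta}\Sigma]\le3e^n\kappa_me^{-m/20}\lesssim e^{-m/20}.$$

*Step 4: the norm.* We have $\theta r=1-r$ and $r\ge\frac14$. Also $Y_0$ is independent of $\Sigma$, and $\mathbb E|Y_0|^2\asymp\ell$. Hölder's inequality gives
$$\mathbb E_\epsilon\mathbb E|F|^p\lesssim\ell\,\mathbb E\Sigma^r\le\ell\,\big(\mathbb E[M^{-\theta}\Sigma]\big)^r(\mathbb EM)^{1-r}\lesssim\ell\,me^{-m/80}.\tag{3.2}$$

*Step 5: truncation.* The Taylor series of $F$ converges absolutely on the closed polydisc, uniformly in $\epsilon$. So (3.1) and (3.2) persist for a long enough truncation.

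Suppose that $\ell=1$. The Dirichlet coefficients $b_\nu$ of $F$ are dominated by those of $3e^n\prod_{q\le x_m}(1-q^{-1/2-s})^{-4}$. With $\eta=e^{-n}=1/\log x_m$, Mertens' estimate shows that $\sum|b_\nu|^2\nu^\eta$ and $\sum|b_\nu|\nu^{\eta-1/2}$ are at most $e^{O(n)}$. So the part of the series with $\nu>\exp(e^{2n})$ is at most $\exp(O(n)-e^n/2)$, both on $\Pi$ and in the $\mathcal H^2$ norm, which dominates the $\mathcal H^p$ norm. Discarding it preserves (3.1) and (3.2).

Finally, integrate (3.1) against $\mu$ and compare with (3.2). Since $m\gtrsim\beta_pn^{1/3}$, some choice of $\epsilon$ gives the required polynomial. ∎

## 4. Conditioned Poisson measures

Fix $x\ge e$. For $w$ in the square $0\le\delta,t\le1$, put $h=h(w)=\delta+1/\log x$. Call a finite set of such points *sparse* if, for each $\eta>0$ and each interval $I$ of length $\eta$, at most $20$ of them satisfy $\eta\le h<2\eta$ and $t\in I$.

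**Proposition 5.** *Let $w_1,\dots,w_K$ be sparse, with $h_j=h(w_j)$. Let $n\ge\log(3K)$, and let $m\ge1$ be an integer. There are probability measures $Q_j$ on $\mathbb T_x$ whose geometric means $\mathrm{GM}_j(G)=\exp\int\log G\,dQ_j$ satisfy, for all polynomials $F$ and all continuous $G\ge0$,*
$$|F(a(w_j))|\le\mathrm{GM}_j(|F|),\tag{4.1}$$
$$h_j\,\mathrm{GM}_j(G)\le e^{Cm}\,\mathbb EG,\tag{4.2}$$
$$\sum_{j=1}^Kh_j\,\mathrm{GM}_j(G)\le n^2e^{Cm+C\sqrt{n/m}}\,\mathbb EG.\tag{4.3}$$

*Proof. Step 1: prime sums.* For a point $w$, put $a=a(w)$ and $v(y)=\sum_{y<q\le x}|a_q|^2$. Then
$$v(e^U)=\log\frac1{hU}+O(1)\qquad\big(\tfrac1{10}\le U\le1/h\big).\tag{4.4}$$
This follows from (2.1), since $e^{-2\delta u}=1+O(hu)$ for $u\le1/h$, and $e^{-2\delta u}\le e^2e^{-2hu}$ for $u\le\log x$. In particular $v(1)=\log(1/h)+O(1)$.

*Step 2: a small-ball event.* Take the largest set of primes of the form $\{y<q\le x\}$ with $v(y)\le4n$, and list it in decreasing order. Since $|a_q|^2\le\frac12$, we can split it greedily into at most $m$ consecutive blocks, each with
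$$\sum|a_q|^2\le L^2:=4n/m+1 .$$

Let $\omega$ be uniform on $\mathbb T_x$. Call a block *good* if, within that block, all partial sums of $\sum\bar a_q\omega_q$ have modulus at most $2L$ and all partial sums of $\sum(\bar a_q\omega_q)^2$ have modulus at most $2$. By Kolmogorov's inequality and $\sum q^{-2}<1$, each block is good with probability at least $\frac12$.

Let $\Omega$ be the event that all blocks are good and that, for each $k$, the sum of $\bar a_q\omega_q$ over the first $k$ blocks has modulus at most $2L$.

Goodness is unchanged when the variables of one block are multiplied by a common $\lambda\in\mathbb T$. Also, if $|\xi_1|,|\xi_2|\le2L$, then $|\xi_1+\lambda\xi_2|\le2L$ for at least a third of all $\lambda\in\mathbb T$. Conditioning block by block therefore gives $\mathbb P(\Omega)\ge6^{-m}$.

Expanding the logarithm to second order shows that, on $\Omega$,
$$\prod_{y<q\le x}|1+\bar a_q\omega_q|\ge\Gamma^{-1}\quad\text{whenever }v(y)\le4n,\qquad\Gamma:=e^{4L+m+C}.\tag{4.5}$$

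*Step 3: the measures.* Let $Q$ be the law of $\psi_a(\omega)$ conditioned on $\Omega$. Thus $Q$ has density $\mathbf 1_EW/\mathbb P(\Omega)$, where $E=\psi_a(\Omega)$ and $W(z)=\prod_qP_{a_q}(z_q)$.

The event $\Omega$ is invariant under $\omega\mapsto\lambda\omega$ for $\lambda\in\mathbb T$. For each $\omega$, the function $\lambda\mapsto F(\psi_a(\lambda\omega))$ is holomorphic near the closed disc and equals $F(a)$ at $0$. Averaging Jensen's inequality over $\omega\in\Omega$ proves (4.1).

The same invariance and (2.2) give $\mathrm{GM}(W)=\prod(1-|a_q|^2)^{-1}\asymp1/h$. Geometric means are at most arithmetic means, so
$$h\,\mathrm{GM}(G)\asymp\mathrm{GM}(G/W)\le6^m\,\mathbb EG .$$
This is (4.2). Applying the same argument to $\sqrt{G/W}$ gives
$$\big(h\,\mathrm{GM}(G)\big)^{1/2}\lesssim6^m\,\mathbb E[\sqrt G\,g],\qquad g=\mathbf 1_E\sqrt W .$$
To prove (4.3), it now suffices to show that the Gram matrix of the corresponding functions $g_1,\dots,g_K$ has norm $O(n^2\Gamma^2)$.

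*Step 4: correlations.* Let $w'$ be a second point, possibly equal to $w$, and mark its associated objects with a dash. Put
$$d=h+h'+|t-t'|\le5,\qquad\rho=\sqrt{hh'}/d .$$
We claim that
$$\mathbb E[gg']\lesssim\Gamma^2\rho^{1+1/n}+e^{-n}.\tag{4.6}$$

Take $y=e^{1/d}$, and write $v=v(y)$ and $v'=v'(y)$. By (4.4), $\rho\asymp e^{-(v+v')/2}$. Moreover
$$\sum_{y<q\le x}a_q\overline{a'_q}=O(1).\tag{4.7}$$
To see this, apply (2.1) with $U=1/d$ and $\xi=\delta+\delta'+i(t-t')$. Either $\log x\le4U$ or $|\xi|\ge d/3$, and in both cases the integral is bounded.

Factor $W=W_\le W_>$ according to whether $q\le y$ or $q>y$.

Suppose first that $v+v'\le4n$. By (2.2) and (4.5), $\sqrt{W_>}\ge e^{v/2}/\Gamma$ on $E$. Hence $g\le\Gamma e^{-v/2}\sqrt{W_\le}\,W_>$, and likewise for $g'$. Cauchy–Schwarz gives $\mathbb E\sqrt{W_\le W_\le'}\le1$. Also
$$\mathbb E[P_{a_q}P_{a_q'}]=1+2\Re\big(a_q\overline{a_q'}\big)+O(q^{-2}),$$
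so (4.7) gives $\mathbb E[W_>W_>']\lesssim1$. By independence, $\mathbb E[gg']\lesssim\Gamma^2\rho$. Since $\rho\gtrsim e^{-4n}$, we have $\rho\lesssim\rho^{1+1/n}$.

Suppose next that $v+v'>4n$. From $\sqrt{P_a(z)}=1+\Re(\bar az)+O(|a|^2)$ we get
$$\mathbb E\sqrt{P_{a_q}P_{a'_q}}=1-\tfrac12\mathbb E\Big(\sqrt{P_{a_q}}-\sqrt{P_{a_q'}}\Big)^2=1-\tfrac14|a_q-a_q'|^2+O(q^{-3/2}).$$
With (4.7), this gives $\mathbb E[gg']\le\mathbb E\sqrt{W_>W_>'}\lesssim e^{-(v+v')/4}\le e^{-n}$. This proves (4.6).

*Step 5: Schur's test.* The Gram matrix has nonnegative entries. The term $e^{-n}$ contributes at most $Ke^{-n}\le1$ to its norm.

Put $\varepsilon=1/n$. By sparseness, the sum of $d(w,w_j)^{-1-\varepsilon}$ over the points with $\eta\le h_j<2\eta$ is $O(\varepsilon^{-1}\eta^{-1}(h+\eta)^{-\varepsilon})$. Therefore
$$\sum_j\rho(w,w_j)^{1+\varepsilon}\sqrt{h_j}\lesssim\frac{\sqrt h}\varepsilon\sum_{\eta\in2^{\mathbb Z}}\frac{(h\eta)^{\varepsilon/2}}{(h+\eta)^\varepsilon}\lesssim\frac{\sqrt h}{\varepsilon^2}.$$
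Schur's test gives the required bound $O(n^2\Gamma^2)$. ∎

A *Whitney square* is a set
$$R=\{2^{-k}<\delta\le2^{1-k},\ l2^{-k}\le t<(l+1)2^{-k}\},\qquad k\ge1,\ l\in\mathbb Z,$$
and $\ell_R=2^{-k}$ is its side. The $j$-th *strip* is $\{j\le t<j+1\}$.

**Corollary 6.** *There is an absolute constant $A_0$ such that, for any family $\mathcal R$ of $K$ distinct Whitney squares in one strip, any $p>0$ and any Dirichlet polynomial $f$,*
$$\sum_{R\in\mathcal R}\ell_R\sup_R|f|^p\lesssim e^{A_0(\log K)^{1/3}}\|f\|_p^p .$$

*Proof.* Translate to the strip $0\le t<1$ and choose any point in each square. Take $x$ so large that $f$ involves only primes $q\le x$ and $1/\log x\le\min\ell_R$. The point in $R$ has $\ell_R<h\le3\ell_R$, so the points are sparse. Apply (4.1) and (4.3) with $G=|F|^p$, $n=\log(3K)$ and $m=\lceil n^{1/3}\rceil$. ∎

## 5. Proof of Theorem 1

**Lower bounds.** Apply Proposition 4 with $\ell=1$ to length measure on the relevant segment. Take $n=\frac13\log\log N$ for $\Lambda_p(N)$, and $n=\log(1/\delta)$ for $\Lambda_p^*(\delta)$.

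**Reduction to $\Lambda_p^*$.** If $f$ has length $N$, then $|N^{s-1/2}f(s)|^p$ is bounded and subharmonic in $\Re s\le\frac12+1/\log N$. Majorizing it by its Poisson integral gives $\Lambda_p(N)\le e^p\Lambda_p^*(1/\log N)$. So it remains to bound $\Lambda_p^*(\delta)$, and by density we may test on polynomials $f\neq0$.

**The case $p\le1$.** Here $\beta_p\ge1$. The segment is covered by at most $2/\delta$ Whitney squares, so Corollary 6 gives the bound.

**The case $1<p<2$.** Corollary 6 already gives the right order for fixed $p$. We now obtain the factor $\beta_p$.

Put $r=p/2$, $n=\lceil\log(1/\delta)\rceil$, and $x_k=\exp(e^k)$ for $0\le k\le n$. Let $x_{n+1}>x_n$ exceed all primes occurring in $f$. Let $F_k$ be the Bohr lift of $f$ with $z_q$ set to $0$ for $q>x_k$, so that $\mathbb E|F_k|^p\le\|f\|_p^p$. Then
$$f(w)=F_0(a(w))+\sum_{k=0}^n\Delta_k(w),\qquad\Delta_k(w)=(F_{k+1}-F_k)(a(w)).$$
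The first term involves only the prime $2$ and is $O(\|f\|_p)$.

Fix $k$. Let $K=\lceil e^k\rceil$, let $0\le\tau\le1/K$, and put $w_j=\frac12+\delta+i(\tau+j/K)$ for $0\le j<K$. With $x=x_k$, these points have $h=\delta+e^{-k}\in[e^{-k},4e^{-k}]$ and are sparse. On $\mathbb T_{x_k}$ define
$$D_j(z)=F_{k+1}\big(z,(q^{-w_j})_{x_k<q\le x_{k+1}}\big)-F_k(z),\qquad\Sigma=\|f\|_p^2+\sum_j|D_j|^2 .$$
Thus $D_j(a(w_j))=\Delta_k(w_j)$.

We can write $D_j(z)=\sum_{\nu>1}b_\nu(z)\nu^{-w_j}$, where $b_\nu(z)$ are the coefficients of $F_{k+1}(z,\cdot)$ and $\nu$ is composed of primes in $(x_k,x_{k+1}]$. The vectors $(\sqrt{d(\nu)}\,\nu^{-w_j})_{\nu>1}$ have Gram matrix
$$\prod_{x_k<q\le x_{k+1}}\big(1-q^{-w_j-\bar w_{j'}}\big)^{-2}-1=O\Big(\frac1{1+|j-j'|}\Big).$$
This estimate follows from (2.1). The integral there is $O(1/|j-j'|)$. It is also $O(1)$, because $V=eU$ when $k<n$, and $\delta U\ge1$ when $k=n$. The error term and the higher prime powers contribute $O(e^{-k})$.

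So the Gram matrix has norm $O(n)$. Helson's inequality in the variables $x_k<q\le x_{k+1}$ gives $\sum_j|D_j(z)|^2\lesssim n\|F_{k+1}(z,\cdot)\|_p^2$. Hence
$$\mathbb E\Sigma^r\lesssim n\|f\|_p^p .$$

Apply Proposition 5 with $n+2$ in place of $n$. Write $|D_j|^p=(|D_j|^2\Sigma^{r-1})^r(\Sigma^r)^{1-r}$. By (4.1) and Hölder's inequality,
$$\sum_jh|\Delta_k(w_j)|^p\le\Big(\sum_jh\,\mathrm{GM}_j(|D_j|^2\Sigma^{r-1})\Big)^r\Big(\sum_jh\,\mathrm{GM}_j(\Sigma^r)\Big)^{1-r}.$$
By (4.2), the first sum on the right is at most $e^{Cm}\mathbb E\Sigma^r$. The second is bounded by (4.3). Therefore
$$\sum_jh|\Delta_k(w_j)|^p\lesssim n^3\exp\big(Cm+C(2-p)\sqrt{n/m}\big)\|f\|_p^p .$$
Take $m=\lceil\beta_pn^{1/3}\rceil$, average over $\tau$, and sum over $k$ by Minkowski's inequality. This gives $\Lambda_p^*(\delta)\lesssim n^5e^{C\beta_pn^{1/3}}$. The factor $n^5$ is absorbed when $\delta\le\delta_0(p)$. ∎

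## 6. Proof of Theorem 2

From now on implied constants may depend on $\varphi$ and $p$.

We recall some standard facts (see [BP] and [BK, Sections 2–3]). A symbol $\varphi\in\mathfrak G_0$ has $\Re\varphi(+\infty)>\frac12$, and it has boundary values $\varphi^*$ almost everywhere on $\mathbb T^\infty$. Their distribution $\mu=\mu_\varphi$ is a probability measure on $\{\delta\ge0\}$.

Let $g$ be a Dirichlet polynomial, or let $g(w)=1/(w-w_0)$ with $\Re w_0<\frac12$. Then $g\circ\varphi$ is a bounded Dirichlet series with boundary function $g\circ\varphi^*$. Consequently
$$\|g\circ\varphi\|_p^p=\int|g|^pd\mu,\qquad\int g\,d\mu=g(\varphi(+\infty)).\tag{6.1}$$

Fix $\tau$, and write $\xi=w-\frac12-i\tau$ and $\xi_0=\varphi(+\infty)-\frac12-i\tau$. Taking $g=1/(\xi+h)$ gives an identity of Carleman type:
$$\Theta(h)+D(h)=\Re\frac1{\xi_0+h},\qquad\Theta(h)=\int\frac{h\,d\mu}{|\xi+h|^2},\quad D(h)=\int\frac{\delta\,d\mu}{|\xi+h|^2}.\tag{6.2}$$
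In particular, with a constant depending only on $\varphi(+\infty)$,
$$\mu(S(\tau,h))\le5h\,\Theta(h)\lesssim\frac h{1+\tau^2}\qquad(0<h\le1).\tag{6.3}$$

The next lemma is standard in substance.

**Lemma 7.** *(i) Suppose that $\int_{\delta\le\eta}|f|^pd\mu\le\varepsilon(\eta)\|f\|_p^p$ for all Dirichlet polynomials, where $\varepsilon(\eta)\to0$ as $\eta\to0$. Then $C_\varphi$ is compact on $\mathcal H^p$.*

*(ii) $C_\varphi$ is compact on $\mathcal H^2$ if and only if $\varrho(h)\to0$. In that case $\mu(\{\delta=0\})=0$.*

*Proof.* (i) A sequence of polynomials bounded in $\mathcal H^p$ is uniformly bounded on each half-plane $\delta>\eta$. By Montel's theorem, dominated convergence and the hypothesis, it has a subsequence that is Cauchy in $L^p(\mu)$. Now use (6.1) and density.

(ii) The polynomials $\sqrt h\sum_{\log\nu\le1/(2h)}\nu^{-1/2+i\tau-s}$ are bounded in $\mathcal H^2$. They tend weakly to $0$ as $h\to0$, however $\tau$ varies, and have modulus $\gtrsim h^{-1/2}$ on $S(\tau,h)$. So compactness implies $\varrho(h)\to0$. Covering a segment by small boxes shows that $\varrho(h)\to0$ implies $\mu(\{\delta=0\})=0$.

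Conversely, suppose that $\varrho(h)\to0$. By (6.3), the restriction of $\mu$ to the part $\delta\le\eta$ of the $j$-th strip has classical Carleson constant
$$\lesssim\min\big(\sup\nolimits_{h\le\eta}\varrho(h),\,(1+j^2)^{-1}\big).$$
By the local embedding for $p=2$, the function $f(w)/(w-ij)$ has norm $\lesssim\|f\|_2$ in the Hardy space of the half-plane. Apply Carleson's embedding theorem, sum over $j$, and use (i). ∎

### Part (a)

Let $h$ be small and put $k=\lfloor\frac12\log_2(1/h)\rfloor$. All estimates below are uniform in $\tau$.

By (6.2), the nonnegative, nonincreasing function $D$ is bounded. So some $\ell\in\{2^{-1},\dots,2^{-k}\}$ satisfies $D(\ell)-D(2\ell)\lesssim1/k$. On $S(\tau,\ell)$ we have $|\xi+\ell|^{-2}-|\xi+2\ell|^{-2}\gtrsim\ell^{-2}$. Hence
$$\int_{S(\tau,\ell)}\delta\,d\mu\lesssim\ell^2/k .$$

The part of $S(\tau,\ell)$ with $\delta>\ell/\sqrt k$ therefore has mass $\lesssim\ell/\sqrt k$. The remaining part is a rectangle as in Proposition 4, with $n=\frac12\log k$. Since $C_\varphi$ is bounded on $\mathcal H^p$, that proposition and (6.1) bound its mass by $O(\varepsilon\ell)$, where $\varepsilon=e^{-c\beta_pn^{1/3}}\ge k^{-1/2}$. Thus $\mu(S(\tau,\ell))\lesssim\varepsilon\ell$.

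Put $h'=\sqrt\varepsilon\,\ell$. Then $h'\ge k^{-1/4}\sqrt h\ge h$. Since $\mu(S(\tau,u))\lesssim u$ for all $u>0$, a dyadic decomposition gives
$$\Theta(h')\le\frac{\mu(S(\tau,\ell))}{h'}+h'\int_{S(\tau,\ell)^c}\frac{d\mu}{|\xi|^2}\lesssim\frac{\varepsilon\ell}{h'}+\frac{h'}\ell=2\sqrt\varepsilon .$$
Finally, $D(h)\ge D(h')$, and $\Re\frac1{\xi_0+h}$ is uniformly Lipschitz in $h$. So (6.2) gives $\Theta(h)\le\Theta(h')+O(h')\lesssim\sqrt\varepsilon$. By (6.3), $\varrho(h)\lesssim\sqrt\varepsilon$, which is the stated rate. Lemma 7(ii) gives compactness. ∎

### Part (b)

Fix an absolute $\ell_0>0$ such that $|\zeta'(1+\xi)|\ge\frac12|\xi|^{-2}$ for $0<|\xi|\le5\ell_0$. Call a Whitney square *small* if $\ell_R\le\ell_0$. Put $A=4A_0+4$.

**Lemma 8.** *Suppose that $\mu(\{\delta=0\})=0$. Suppose also that, among any $K$ distinct small squares in one strip, some square satisfies $\mu(R)/\ell_R\lesssim e^{-A(\log K)^{1/3}}$. Then $C_\varphi$ is compact on every $\mathcal H^p$.*

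*Proof.* List the small squares of positive measure in the $j$-th strip in nonincreasing order of $\mu(R)/\ell_R$. Let $\mathcal R_{j,k}$ consist of those in positions $2^k,\dots,2^{k+1}-1$. A weighted geometric mean of (6.3) and the hypothesis gives
$$\mu(R)/\ell_R\lesssim(1+j^2)^{-3/4}e^{-(A/4)(k\log2)^{1/3}}\qquad(R\in\mathcal R_{j,k}).$$
By Corollary 6,
$$\sum_{R\in\mathcal R_{j,k}}\int_R|f|^pd\mu\lesssim(1+j^2)^{-3/4}e^{-(k\log2)^{1/3}}\|f\|_p^p .$$
These bounds are summable over $j\in\mathbb Z$ and $k\ge0$. Each family $\mathcal R_{j,k}$ is finite, so it misses $\{\delta\le\eta\}$ once $\eta$ is small. Hence Lemma 7(i) applies. ∎

Either hypothesis in (b) gives $\mu(\{\delta=0\})=0$, by Lemma 7(ii).

Assume the bound on $\varrho$. Among $K$ distinct squares in one strip, some square has $\ell_R\le2/K$. Since $\mu(R)/\ell_R\le2\varrho(2\ell_R)$, Lemma 8 applies.

Assume instead the bound on $s_K$. We use a test of Luecking's type [L]. For small squares $R$ in the $j$-th strip, with centres $w_R$, put $e_R(s)=\ell_R^{3/2}\zeta'(s+\bar w_R)$. The sub-mean value property and the local embedding for $p=2$ give
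$$\sum_R|\langle f,e_R\rangle|^2=\sum_R\ell_R^3|f'(w_R)|^2\lesssim\int_0^1\!\!\int_j^{j+1}|f'(w)|^2\delta\,dt\,d\delta\lesssim\sum_\nu|b_\nu|^2\log^2\nu\int_0^1\nu^{-2\delta}\delta\,d\delta\lesssim\|f\|_2^2 .$$
So for any $K$ of these squares, the map $V:\mathbb C^K\to\mathcal H^2$ sending the basis vectors to the $e_R$ has norm $O(1)$. Also $|e_R|^2\gtrsim1/\ell_R$ on $R$. By (6.1) and Fatou's lemma,
$$\sum_R\frac{\mu(R)}{\ell_R}\lesssim\sum_R\|C_\varphi e_R\|_2^2=\|C_\varphi V\|_{\mathrm{HS}}^2\lesssim\sum_{k\le K}s_k^2\lesssim Ke^{-A(\log K)^{1/3}}.$$
For the last step, split the sum at $\sqrt K$. Again Lemma 8 applies. ∎

### Part (c)

For $k\ge1$ let $r_k=1-e^{-k}$, and let $\pi_k$ be probabilities proportional to $e^{-4bk^{1/3}}$. Note that $\sum_{k\ge u}\pi_k\lesssim e^{-3bu^{1/3}}$. Let $B$ be an outer function on the disc whose modulus equals $r_k$ on an arc of measure $\pi_k$, where these arcs partition $\mathbb T$. Put
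$$T(z)=\frac12+\frac{1-z}{1+z},\qquad\varphi(s)=T\big(2^{-s}B(3^{-s})\big).$$
Then $\varphi\in\mathfrak G_0$ and $\mu=\sum\pi_k\sigma_k$, where $\sigma_k$ is the image under $T$ of uniform measure on $|z|=r_k$. At $w=T(z)$ we have $\delta=(1-|z|^2)/|1+z|^2$. So $T$ maps $|z|\le r_k$ into $\delta\ge e^{-k}/2$.

*The two decay conditions.* Inequality (6.3) holds uniformly for the $\sigma_k$, which come from the symbols $T(r_k2^{-s})$. Hence
$$\varrho(h)\lesssim\sum_{e^{-k}\le2h}\pi_k\lesssim e^{-b(\log(1/h))^{1/3}}.$$
If $f\circ T=\sum_{l\ge0}\gamma_lz^l$, then $\sum|\gamma_l|^2\lesssim\|f\|_2^2$ by the local embedding, and $\|C_\varphi f\|_2^2=\sum_l|\gamma_l|^2\sum_k\pi_kr_k^{2l}$. Restricting to the subspace $\gamma_0=\dots=\gamma_{K-1}=0$ gives
$$s_{K+1}^2\lesssim\sum_k\pi_kr_k^{2K}\le e^{-2\sqrt K}+\sum_{k>\frac12\log K}\pi_k\lesssim e^{-2b(\log K)^{1/3}}.$$

*Unboundedness.* The half-circle $|z|=r_k$, $\Re z\ge0$ is mapped into the rectangle $\{\delta\le e^{1-k},\,|t|\le1\}$. This rectangle therefore has mass at least $\pi_k/2$. By Proposition 4, $C_\varphi$ is unbounded on $\mathcal H^p$ if $b<c\beta_p$.

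*Boundedness.* Majorize $|f|^p$ by its Poisson integral in the half-plane $\delta\ge e^{-k}/2$. The $\sigma_k$-mean of this majorant is its value at $\frac32$. So $\int|f|^pd\sigma_k\lesssim\Lambda_p^*(e^{-k}/2)\|f\|_p^p$. By Theorem 1, the sum against $\pi_k$ converges if $b>C\beta_p$. ∎

### Part (d)

Let $\lambda(u)=2A(\log u)^{1/3}$. For a large constant $u_0$ put
$$\Psi(z)=z\exp\lambda\big(u_0+\log(2/z)\big)\quad(|z-1|\le1,\ z\ne0),\qquad\varphi(s)=\tfrac12+\Psi(1-2^{-s}).$$
Write $u=u_0+\log(2/|z|)$ and $\alpha=\arg z$. Then
$$\lambda(u-i\alpha)=\lambda(u)-i\alpha\lambda'(u)\big(1+O(1/u)\big),\qquad2u^{-2}\le\lambda'(u)\le\tfrac12 .$$
Hence $|\Psi(z)|\asymp|z|e^{\lambda(u)}$ and $|\arg\Psi(z)|\le\frac\pi2(1-u^{-2})$. Thus $\varphi\in\mathfrak G_0$. The support of $\mu$ is compact and meets $\{\delta=0\}$ only at $\frac12$, which has no mass.

As $z\to0$ we have $z\Psi'(z)/\Psi(z)\to1$. So for small $\vartheta>0$, the functions $|\Psi(1-e^{\pm i\vartheta})|$ increase with derivative $\asymp e^{\lambda(u)}$. Consider the annulus $e^{-k-1}\le|w-\frac12|\le e^{-k}$ for large $k$. There $u\asymp k$, and so:

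* the $\mu$-distribution of $|w-\frac12|$ has density $\asymp e^{-\lambda(k)}$;
* $\mu$ is carried by the set where $\delta\gtrsim e^{-k}k^{-2}$.

The first fact gives the stated lower bound on $\varrho$. By the second, the support of $\mu$ in the annulus meets $O(k^2)$ Whitney squares. By the first, each of them has $\mu(R)/\ell_R\lesssim e^{-\lambda(k)}$.

Thus all but $O(k^3)$ Whitney squares satisfy $\mu(R)/\ell_R\lesssim e^{-\lambda(k)}$. Take $k$ to be a small multiple of $K^{1/3}$. Since $2\cdot3^{-1/3}>1$, Lemma 8 applies. ∎

## 7. Proof of Theorem 3

The implication 4 ⇒ 1 is trivial, and 1 ⇒ 2 is Theorem 2(a).

By Kronecker's theorem, $u=\Re\Phi-\frac12$ is nonnegative on $\mathbb T^d$. Suppose that $\Phi(z^0)=\frac12+i\tau$ at a point $z^0\in\mathbb T^d$. The harmonic function $\lambda\mapsto\Re\Phi(\lambda z^0)-\frac12$ is positive in the disc and vanishes at $\lambda=1$. By Hopf's lemma and the Cauchy–Riemann equations, $\frac d{d\vartheta}\Im\Phi(e^{i\vartheta}z^0)\ne0$ at $\vartheta=0$. So there are real-analytic coordinates $(\eta,y)\in\mathbb R\times\mathbb R^{d-1}$, centred at $z^0$, with $\eta=\Im\Phi-\tau$.

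*2 ⇒ 3.* If 3 fails, choose $z^0$ on the submanifold. Near $z^0$ the submanifold coincides with $\{\eta=0\}$. Thus $u(0,y)\equiv0$, and $u\lesssim|\eta|$ near $z^0$. It follows that $\mu(S(\tau,h))\gtrsim h$ for small $h$. By Lemma 7(ii), $C_\varphi$ is not compact on $\mathcal H^2$.

*3 ⇒ 4.* At each zero $z^0$ of $u$, the analytic function $u(0,\cdot)$ does not vanish identically near $0$. After a linear change of $y$, some derivative $\partial_{y_1}^ku$ with $k\ge1$ is therefore bounded away from zero on a small coordinate cube.

Recall the standard sublevel set estimate: if a real function $g$ has $|g^{(k)}|\ge1$ on an interval, then $|\{|g|\le h\}|\le C_kh^{1/k}$. Apply it in the variable $y_1$. The part of the cube on which $\Phi\in S(\tau',h)$ then has measure $O(h^{1+1/k})$, uniformly in $\tau'$.

Finitely many such cubes cover the zero set of $u$, and $u$ is bounded away from zero outside them. Hence $\varrho(h)=O(h^\varepsilon)$ for some $\varepsilon>0$, and Theorem 2(b) gives 4.

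For $\varphi(s)=\frac32-2^{-s}$ we have $d=1$ and $\Phi(1)=\frac12$, so 3 fails. ∎
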